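\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\Ca}{Cap}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\allowdisplaybreaks
\title[The resistance exponent of critical long-range percolation]
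{\bfseries Sharp asymptotics and universality of the resistance exponent in one-dimensional critical long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Join two sites of $\Z$ at distance $k$ with probability $p_k\sim\beta k^{-2}$. For the scale-invariant version of this model, which contains all nearest-neighbour edges, Ding, Fan and Huang showed that effective resistances grow with some exponent $\delta(\beta)\in(0,1)$. We prove that $\delta(\beta)\sim 2/(\pi^2\beta)$ as $\beta\to\infty$, that $\delta$ is continuous and strictly decreasing, and that it obeys an explicit bound for every $\beta$. We then show that this one function governs every such model which percolates. If the infinite cluster has density $\theta>0$, its resistance exponent is $\delta(\beta\theta^2)$ and its spectral dimension is $2/(1+\delta(\beta\theta^2))$. This includes the percolation threshold itself, where the spectral dimension is strictly larger than the Alexander--Orbach value $4/3$.

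\medskip
\noindent\textbf{Keywords:} Long-range percolation, effective resistance, spectral dimension, universality.

\noindent\textbf{MSC 2020:} 60K35, 60K37, 82B27, 82B43
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In long-range percolation (LRP) on $\Z$, each pair $\{x,y\}$ is an open edge with probability $p_{|x-y|}\in[0,1]$, independently of the other pairs. The decay
\begin{equation}\label{kernel}
\lim_{k\to\infty}k^2p_k=\beta\in(0,\infty)
\end{equation}
is called critical, because every length scale then contributes equally. Write $\omega$ for the graph of open edges, $\cC_\infty$ for the set of sites in infinite clusters, and $\theta=\PP[0\in\cC_\infty]$. Newman and Schulman \cite{NS86} showed that $\theta$ can be positive even if $p_k<1$ for all $k$. Aizenman and Newman \cite{AN86} showed that in this case
\begin{equation}\label{AN}
\theta>0\quad\text{implies}\quad\beta\theta^2\ge1 .
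\end{equation}
As a result, an infinite cluster is already present at the percolation threshold.

The behaviour of the random walk on the infinite cluster is controlled by effective resistances. Let $\cE(f)=\sum_{\{x,y\}\in\omega}|f(x)-f(y)|^2$ and, for disjoint sets $A,B$, put
\[
R(A,B)^{-1}=\Ca(A,B)=\inf\{\cE(f):\ f|_A=1,\ f|_B=0\}.
\]
Ding, Fan and Huang \cite{DFH25} treated the \emph{$\beta$-LRP model}, defined by
\begin{equation}\label{betaLRP}
p_1=1,\qquad p_k=1-e^{-\beta J_k},\quad J_k=\int_0^1\!\!\int_k^{k+1}\frac{\dd u\dd v}{|u-v|^2}=\log\frac{k^2}{k^2-1}\quad(k\ge2).
\end{equation}
This model is connected and exactly self-similar. They proved that $R(0,[-n,n]^c)$ is of order $n^{\delta(\beta)}$ for some $\delta(\beta)\in(0,1)$.

Two basic questions remain. The exponent comes from Fekete's lemma, so what is its value? And what happens when the infinite cluster is a genuinely random subset of $\Z$, in particular at the threshold? Our first result concerns the first question.

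\begin{theorem}\label{thm1}
The map $\beta\mapsto\delta(\beta)$ is a continuous, strictly decreasing bijection from $(0,\infty)$ onto $(0,1)$. As $\beta\to\infty$,
\begin{equation}\label{asym}
\delta(\beta)=\frac{2}{\pi^2\beta}+O\Big(\frac{\log^2\beta}{\beta^2}\Big).
\end{equation}
Moreover, for every $\beta>0$ the exponent $\delta=\delta(\beta)$ satisfies
\begin{equation}\label{explicit}
\beta\le 1-\delta+\frac{1+\delta}{\pi}\cot\frac{\pi\delta}{2}.
\end{equation}
\end{theorem}

Our second result answers the second question. Let $(X_t)$ be the simple random walk on $\omega$ started from $0$, with quenched law $\mathbf P_0$, and let $\tau_n$ be its exit time from $[-n,n]$.

\begin{theorem}\label{thm2}
Assume \eqref{kernel} and $\theta>0$, and put $\delta_*=\delta(\beta\theta^2)$. Almost surely on $\{0\in\cC_\infty\}$,
\[
R(0,[-n,n]^c)=n^{\delta_*+o(1)},\qquad \mathbf E_0[\tau_n]=n^{1+\delta_*+o(1)},\qquad \mathbf P_0[X_{2t}=0]=t^{-\frac1{1+\delta_*}+o(1)}.
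\]
In particular, the spectral dimension $d_s=-2\lim_t\log\mathbf P_0[X_{2t}=0]/\log t$ exists and equals $2/(1+\delta(\beta\theta^2))$.
\end{theorem}

Thus the short edges influence these exponents only through $\theta$. The theorem assumes no rate of convergence in \eqref{kernel} and no distance from the threshold.

\begin{corollary}\label{cor}
Let $p_k=1-e^{-\beta w_k}$, where $w_k>0$ and $k^2w_k\to1$, and let $\beta_c$ be the percolation threshold. For every $\beta\ge\beta_c$, including $\beta=\beta_c$, the infinite cluster has a spectral dimension $d_s(\beta)\in(4/3,2)$. It is strictly increasing in $\beta$, and $2-d_s(\beta)\sim4/(\pi^2\beta)$ as $\beta\to\infty$.
\end{corollary}

\begin{remark}
(1) The value $4/3$ was proposed for critical percolation clusters by Alexander and Orbach \cite{AO82}. By Corollary \ref{cor}, it is wrong at every inverse-square threshold of this kind.

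(2) Proposition \ref{prop-up} gives a sharper but less explicit form of \eqref{explicit}. We do not obtain a closed formula for $\delta(\beta)$.

(3) Theorem \ref{thm2} identifies exponents. Unlike the estimates of \cite{DFH25} for the model \eqref{betaLRP}, it does not give bounds up to constant factors.
\end{remark}

\subsection{Related work}
Berger \cite{Be02} proved that the walk is recurrent under \eqref{kernel}. Can, Croydon and Kumagai \cite{CCK22} determined spectral dimensions of long-range percolation clusters, leaving aside the one-dimensional inverse-square case. For the $\beta$-LRP model, a polynomial lower bound on the resistance was found in \cite{DFH24} and the exponent was constructed in \cite{DFH25}. Fan and Huang \cite{FH25} deduced that $d_s=2/(1+\delta(\beta))$, and fluctuations of the heat kernel are studied in \cite{FHK26}. B\"aumler and Hutchcroft \cite{BH26} construct distance and resistance exponents for a general class of self-similar random quotients of the line.

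The graph distance in the $\beta$-LRP model also has an exponent \cite{DS13,Ba23}. B\"aumler \cite{Ba23,Ba22} showed that it is continuous, strictly decreasing, and of order $1/\log\beta$ for large $\beta$. Since resistance is at most distance, this gave $0<\delta(\beta)\le C/\log\beta$, the best earlier estimate for large $\beta$ that we know of. By \eqref{asym}, the two exponents have different orders of magnitude.

We know of no earlier determination of the resistance exponent under \eqref{kernel} when $\theta<1$. For the related exponent of ball growth, Grassberger \cite{Gr13} observed numerically that it varies continuously down to the threshold. The parameter $\beta\theta^2$ is familiar from \cite{AN86} and from the work of Imbrie and Newman \cite{IN88} on correlations; see also \cite{DGT24}. Equality in \eqref{AN} at the threshold, whose Ising analogue is proved in \cite{Bh26}, is not needed here.

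We use the following known facts. Here $R_I$ denotes resistance in the graph $\omega|_I$ induced on $I$.

\begin{lemma}\label{inputs}
For the $\beta$-LRP model, with $\delta=\delta(\beta)\in(0,1)$ and constants depending on $\beta$, the following hold for $n\ge2$.
\begin{enumerate}
\item \cite[Proposition 3.1, Lemma 5.3, Section 7]{DFH25} We have $\delta\ge1-\beta$ and
\[cn^\delta\le\EE R_{[0,n)}(0,n-1)\le\max_{x,y\in[0,n)}\EE R_{[0,n)}(x,y)\le Cn^\delta .\]
\item \cite[Corollary 1.2]{DFH25} There is $q>0$ such that $\PP[R(0,[-n,n]^c)\ge\varepsilon n^\delta]\ge1-\varepsilon^q$ for all small $\varepsilon$.
\item \cite[Proposition 3.1]{FH25} For each $m\in\N$, $\EE[\max_{x\in[0,n)}R_{[0,n)}(0,x)^m]\le C_mn^{\delta m}$.
\item \cite[Lemma 2.3]{DFH25} If $g$ is the unit current from $0$ to $n-1$ in $[0,n)$, then for each site $x$, $\EE[(\sum_yg_{yx}^+)^2]\le C\,\EE[\sum_y(g_{yx}^+)^2]$.
\end{enumerate}
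\end{lemma}

\subsection{Outline of the proof}
For Theorem \ref{thm1} we insert the edges in order of increasing length, in the spirit of Bruggeman's differential effective medium scheme \cite{Br35}. In Section \ref{sec-up}, convexity turns that approximation into a true inequality for the mean Green function, and this bounds $\delta$ from above.

Section \ref{sec-low} gives the matching lower bound. There we reduce the network to a random set of terminals and thin this set out while the edges are inserted. Convexity now works in the opposite direction. The two inequalities give the same constant $2/\pi^2$.

The idea behind Theorem \ref{thm2} goes back to \cite{AN86}: a long edge is useful only if both of its endpoints lie in large clusters, so on large scales one should see the $\beta\theta^2$-LRP model. To justify this we need local uniqueness of large clusters, and at the threshold we cannot obtain it by sprinkling. In Section \ref{sec-uniq} we prove it at most scales by counting cycles, and then extend it to all scales.

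Sections \ref{sec-Rup} and \ref{sec-Rlow} transfer the exponent by renormalization. The lifting of flows and the coarse-graining around bad blocks are adapted from \cite{DFH25}. The new difficulty is that Section \ref{sec-uniq} gives no rate, while at the threshold no loss of density can be afforded. We meet it with a subadditive functional which takes all clusters of an interval into account, so that nothing is discarded. Strict monotonicity is proved in Section \ref{sec-strict}, and Section \ref{sec-final} completes the proofs.

\subsection{Notational conventions}
Intervals of sites are intervals of integers, and $|A|$ is the cardinality of $A$. The length of $\{x,y\}$ is $|x-y|$, and $\omega_r$ is the graph of open edges of length at most $r$. For a finite connected graph, $\diam$ is its diameter in the resistance metric. Constants $c,C$ may change from line to line. We write w.h.p.\ for ``with probability tending to one''. For standard facts on electric networks we refer to \cite{LP16}. Note that $k^{-2}\le J_k\le(k^2-1)^{-1}$. We also use the classical integral
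\begin{equation}\label{kappa}
\kappa_\gamma:=\int_0^\infty\frac{1-\cos v}{v^{2+\gamma}}\dd v=\frac{\pi}{2\Gamma(2+\gamma)\cos(\pi\gamma/2)},\qquad-1<\gamma<1.
\end{equation}

\section{An upper bound on the exponent}\label{sec-up}
For $\gamma\in(0,1)$ define
\[
\Psi_\gamma(s)=\int_0^1\frac{1-\cos sv}{v^{2+\gamma}}\dd v,\qquad F(\gamma)=\frac1\pi\int_0^\infty\frac{1-\cos s}{\Psi_\gamma(s)}\dd s .
\]
Since $\Psi_\gamma(s)\ge c\min\{s^2,s^{1+\gamma}\}$, the function $F$ is finite and continuous. In this section we prove the following bound.

\begin{proposition}\label{prop-up}
For all $\beta>0$ we have $\beta\le F(\delta(\beta))$. For all $\gamma\in(0,1)$,
\begin{equation}\label{Fbound}
F(\gamma)\le1-\gamma+\frac{1+\gamma}\pi\cot\frac{\pi\gamma}2 .
\end{equation}
\end{proposition}

\subsection{A differential inequality for the mean Green function}
Start at time $t=1$ with the cycle $\Z/N\Z$, where $N$ is large. For $2\le k<N/2$, during the time interval $(k-1,k]$, let each pair at distance $k$ receive edges of unit conductance at Poisson rate $\beta k^{-2}$. Let $R_t$ be the resistance in this multigraph at time $t$, and set
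\[
u^N_k=1+\EE R_{k-1}(0,k)\le k+1,\qquad u_k=\limsup_{N\to\infty}u_k^N .
\]
Frequencies $\xi$ range over $(2\pi/N)\Z\cap(-\pi,\pi]$.

\begin{lemma}\label{lem-dem}
For $2\le k<N/2$,
\[
u^N_k\le1+\frac1N\sum_{\xi\ne0}(1-\cos k\xi)\Big(1-\cos\xi+\beta\sum_{j=2}^{k-1}\frac{1-\cos j\xi}{j^2u_j^N}\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $G_t$ be the pseudo-inverse of the Laplacian at time $t$. By rotation invariance, $e_\xi(x)=N^{-1/2}e^{i\xi x}$ is an eigenvector of $\EE G_t$. For $\xi\neq0$ its eigenvalue $m_t(\xi)$ is positive, and
\begin{equation}\label{Rfourier}
\EE R_t(0,k)=\frac2N\sum_{\xi\ne0}(1-\cos k\xi)\,m_t(\xi).
\end{equation}
Put $d_x=\mathbf 1_{\{x\}}-\mathbf 1_{\{x+j\}}$. By the Sherman--Morrison formula, a new edge $\{x,x+j\}$ subtracts $G_td_xd_x^TG_t/(1+R_t(x,x+j))$ from $G_t$. Hence, for $t\in(j-1,j)$,
\[
-\frac{{\rm d}}{{\rm d}t}m_t(\xi)=\frac\beta{j^2}\sum_x\EE\frac{|\langle e_\xi,G_td_x\rangle|^2}{1+R_t(x,x+j)}
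\ge\frac{2\beta(1-\cos j\xi)}{j^2u^N_j}\,m_t(\xi)^2 .
\]
Here we used $R_t\le R_{j-1}$ and the Cauchy--Schwarz inequality in the form
\begin{equation}\label{CS}
\EE[|X|^2/Y]\ge|\EE X|^2/\EE Y .
\end{equation}
This is a lower bound for the derivative of $1/m_t(\xi)$. Integrate it up to time $k-1$, starting from $1/m_1(\xi)=2(1-\cos\xi)$, and insert the result in \eqref{Rfourier}.
\end{proof}

\begin{lemma}\label{lem-uk}
If $F(\gamma)<\beta$, then $u_k\le Ak^\gamma$ for some $A<\infty$ and all $k\ge2$.
\end{lemma}

\begin{proof}
Let
\[
I_k=\frac1\pi\int_0^\pi\frac{1-\cos k\xi}{\sum_{j=1}^{k-1}(1-\cos j\xi)j^{-2-\gamma}}\dd\xi .
\]
Put $\xi=s/k$. The denominator multiplied by $k^{1+\gamma}$ is a Riemann sum tending to $\Psi_\gamma(s)$. The terms with $j\le\pi/\xi$ show that it is at least $c\min\{s^2,s^{1+\gamma}\}$. By dominated convergence, $k^{-\gamma}I_k\to F(\gamma)$. So there are $\varepsilon>0$ and $k_0$ with $I_k\le(1-\varepsilon)\beta k^\gamma$ for $k\ge k_0$.

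Take $A\ge\max\{\beta,k_0,1/\varepsilon\}$. The claim is trivial for $k<k_0$. If $k\ge k_0$ and the claim holds below $k$, then letting $N\to\infty$ in Lemma \ref{lem-dem} gives $u_k\le1+AI_k/\beta\le Ak^\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-up}}
For $N>4k$, view the edges present at time $k-1$ which touch $(-k,k)$ as edges of $\Z$. Without their multiplicities, they can be coupled to form a subgraph of the $\beta$-LRP model. Their multiplicities are all at most $\log k$ w.h.p. Hence $u_k\ge ck^\delta/\log k$ for large $k$, by Lemma \ref{inputs}(2). By Lemma \ref{lem-uk}, $F(\gamma)\ge\beta$ for every $\gamma<\delta$. Continuity gives $F(\delta)\ge\beta$.

It remains to prove \eqref{Fbound}. Write $\Psi_\gamma(s)=s^{1+\gamma}\Phi(s)$, where
\[
\Phi(s)=\frac12\int_0^sh(v)v^{-\gamma}\dd v=\frac{s^{1-\gamma}}{2(1-\gamma)}\,\bar h(s),\qquad h(v)=\Big(\frac{\sin(v/2)}{v/2}\Big)^2 .
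\]
Thus $\bar h(s)$ is the mean of $h$ under a decreasing probability density on $(0,s)$. Such a density is a mixture of uniform densities on $(0,2u)$ with $u\le s/2$.

For $0<v\le\pi/2$ we have $(\sin v/v)^2\ge1-v^2/3\ge\cos v$. So the uniform mean of $h$ on $(0,2u)$ is at least $\sin(\min\{u,\pi/2\})/u$, which decreases in $u$. It follows that $\bar h(s)^2\ge h(s)$, that is,
\[
\Phi'(s)/\Phi(s)^2\le2(1-\gamma)^2s^{\gamma-2}.
\]
Integrating from $s$ to $\infty$ and using $\Phi(\infty)=\kappa_\gamma$, we get
\[
\frac1{\Psi_\gamma(s)}\le\frac{2(1-\gamma)}{s^2}+\frac1{\kappa_\gamma s^{1+\gamma}} .
\]
Therefore $F(\gamma)\le1-\gamma+\kappa_{\gamma-1}/(\pi\kappa_\gamma)$, which is \eqref{Fbound} by \eqref{kappa}.\qed

\section{A lower bound on the exponent}\label{sec-low}
We now show that Proposition \ref{prop-up} is asymptotically sharp. In this section, constants implicit in $O(\cdot)$ are absolute.

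\begin{proposition}\label{prop-low}
As $\beta\to\infty$, $\delta(\beta)\ge\dfrac2{\pi^2\beta}-O\Big(\dfrac{\log^2\beta}{\beta^2}\Big)$.
\end{proposition}

\subsection{The network seen from random terminals}
For a finite connected network and a set $S$ of vertices, the trace form is
\[
Q_S(f)=\min\{\cE(u):\ u|_S=f|_S\}=\frac12\sum_{x\neq y\in S}c^S(x,y)|f(x)-f(y)|^2,
\]
with symmetric coefficients $c^S\ge0$. Put $c^S(x,x)=0$ and $c^S(x)=\sum_{y\in S}c^S(x,y)$. The star--mesh transformation shows that $c^S(x,y)$ decreases when $S$ is enlarged, and that
\begin{equation}\label{starmesh}
Q_S(f)-Q_{S\setminus\{x\}}(f)=\frac1{c^S(x)}\Big|\sum_{y\in S}c^S(x,y)(f(x)-f(y))\Big|^2\qquad(x\in S),
\end{equation}
where $0/0=0$.

Consider a rotation-invariant random graph on $\Z/N\Z$ which contains the cycle. Let $S$ contain each site with probability $\lambda\in(2/N,1)$, independently of everything else. Define
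\[
c(z)=\EE\,c^{S\cup\{0,z\}}(0,z),\qquad \chi=\lambda\sum_zc(z),\qquad\psi(\xi)=\lambda\sum_zc(z)(1-\cos\xi z),\qquad\sigma=\lambda\psi .
\]
Then $c(z)=c(-z)$ and, with $f_\xi(x)=e^{i\xi x}$,
\[
\chi=\EE\,Q_{S\cup\{0\}}(\mathbf 1_{\{0\}})=\EE\Ca(0,S\setminus\{0\}),\qquad\sigma(\xi)=N^{-1}\EE\,Q_S(f_\xi).
\]
The set $S$ meets $[1,\lceil1/\lambda\rceil]$ with probability at least $1/2$, so $\chi\ge\lambda/4$.

The first lemma describes the effect of adding terminals, and the second that of adding edges.

\begin{lemma}\label{lem-lambda}
We have $\partial_\lambda\sigma\ge\psi^2/\chi$ and $\partial_\lambda\chi\ge\sum_zc(z)^2/(\chi+c(z))$.
\end{lemma}

\begin{proof}
By Russo's formula, $\partial_\lambda\sigma=\EE[Q_{S\cup\{0\}}(f_\xi)-Q_{S\setminus\{0\}}(f_\xi)]$. The first bound follows from \eqref{starmesh} and \eqref{CS}. Similarly, with $S'=S\cup\{0,z\}$,
\[
\partial_\lambda\chi=\sum_{z\ne0}\EE\big[c^{S'}(0,z)^2/c^{S'}(z)\big].
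\]
By monotonicity, $c^{S'}(z)\le c^{S\cup\{z\}}(z)+c^{S'}(0,z)$. The right side has mean $\chi+c(z)$, so \eqref{CS} gives the second bound.
\end{proof}

\begin{lemma}\label{lem-edge}
Let $2\le k<N/2$, and let $\nabla_e$ denote the increase caused by opening the edge $e$. For every $e$ of length $k$,
\begin{equation}\label{edge1}
\EE\,\nabla_eQ_S(f_\xi)\le(1+16\lambda)\chi(1-\cos k\xi)+12\psi(\xi).
\end{equation}
Moreover, $\sum_e\EE\,\nabla_eQ_{S\cup\{0\}}(\mathbf 1_{\{0\}})\le10\chi/\lambda$, where the sum is over all $e$ of length $k$.
\end{lemma}

\begin{proof}
Let $e=\{x,y\}$, $f=f_\xi$ and $D=|f(x)-f(y)|^2=2(1-\cos k\xi)$. If $x,y\notin S$, impose the common value $a=(f(x)+f(y))/2$ at $x$ and $y$. The new edge then carries no energy. By monotonicity of the trace coefficients,
\[
\nabla_eQ_S(f)\le\sum_{v\in\{x,y\}}\sum_{z\in S}c^{S\cup\{v\}}(v,z)|a-f(z)|^2 .
\]
The unrestricted expectation of each inner sum equals
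\[
\chi|a-f(v)|^2+2\psi\operatorname{Re}\big[\overline{(a-f(v))}f(v)\big]+2\psi\le\chi D/4+2\psi .
\]

If $x\in S$ and $y\notin S$, impose the value $f(x)$ at $y$. The increase is at most
\[
\sum_{z\in S\setminus\{x\}}c^{(S\setminus\{x\})\cup\{y\}}(y,z)\,\big(2D+2|f(y)-f(z)|^2\big).
\]
So this case, like the symmetric one, contributes at most $\lambda(2\chi D+4\psi)$. The case $x,y\in S$ contributes at most $\lambda^2D\le4\lambda\chi D$. Adding the contributions gives \eqref{edge1}.

For the second claim, if $0\notin e$, impose the value $0$ at $x$ and $y$. The mean increase is at most $c(x)+c(y)$. If $0\in e$, the increase is at most $1$. The total is at most $2\chi/\lambda+2\le10\chi/\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-low}}
Start from the cycle at time $1$. During $(k-1,k]$, open each pair at distance $k$ at rate $\beta J_k$. At an integer time $r<N/2$, the graph on $[0,r]$ is the $\beta$-LRP model. At time $t$ use the terminal density
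\[
\lambda(t)=\beta^3/t .
\]
Put $\eta=24\beta^{-2}$ and $k=\lceil t\rceil$. By Lemmas \ref{lem-lambda} and \ref{lem-edge}, for $t\ge t_0$ with $t_0=t_0(\beta)$ a large integer, the left derivatives in $t$ satisfy
\begin{align}
\sigma'&\le-\frac{\sigma^2}{\beta^3\chi}+(\beta+1)\chi\,\frac{1-\cos k\xi}{k^2}+\frac{\eta\sigma}t,\label{ode1}\\
t\chi'&\le-\lambda\sum_z\frac{c(z)^2}{\chi+c(z)}+\eta\chi .\label{ode2}
\end{align}

Let $\alpha_0=2/(\pi^2\beta)$ and $\alpha=\alpha_0(1-C_0\beta^{-1}\log^2\beta)$. Here $C_0$ is a large absolute constant, and $\beta$ is so large that $\alpha>0$. We claim that there is $A=A(\beta)$ such that for every integer $r\ge t_0$ and all sufficiently large $N$,
\begin{equation}\label{claimchi}
\chi(t)<At^{-\alpha}\qquad(t_0\le t\le r).
\end{equation}
This suffices. Indeed, at time $r$ the set $S$ meets $[1,r]$ with probability at least $1/2$. So $\chi(r)\ge cr^{-\delta}$ by Lemma \ref{inputs}(1) and Jensen's inequality, and therefore $\delta\ge\alpha$.

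Suppose that \eqref{claimchi} first fails at time $T$. Since $\chi$ is at most the mean degree, taking $A$ large makes $T$ as large as we wish, uniformly in $r$ and $N$. Write $\lambda_T=\lambda(T)$ and $\chi_T=\chi(T)=AT^{-\alpha}$. By the choice of $T$,
\begin{equation}\label{touch}
T\chi'(T)\ge-\alpha\chi_T .
\end{equation}
We derive a contradiction in three steps. We consider only $|\xi|\le\lambda_T$, and put $v=v(\xi)=\pi\beta|\xi|/(2\lambda_T)$.

\smallskip\noindent\emph{Step 1: times up to $T/\beta$.}
Drop the negative term in \eqref{ode1}. Using $\chi(t)\le At^{-\alpha}$ and $\sigma(t_0)\le t_0^3\xi^2$, we obtain
\[
\sigma(T/\beta)\le T^\eta t_0^3\xi^2+(1+O(\beta^{-1}))\,\beta AT^\eta\sum_{k\ge1}\frac{1-\cos k\xi}{k^{2+\alpha+\eta}} .
\]
As $\xi\to0$ the sum is asymptotic to $\kappa_{\alpha+\eta}|\xi|^{1+\alpha+\eta}$, and $\kappa_{\alpha+\eta}=\pi/2+O(\beta^{-1})$. Since $T|\xi|\le\beta^3$, we have $(T|\xi|)^{\alpha+\eta}\le1+O(\beta^{-1}\log\beta)$. For large $T$ the first term is at most $\chi_T|\xi|$. Hence
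\begin{equation}\label{step1}
\sigma(T/\beta)\le\big(1+O(\beta^{-1}\log\beta)\big)\,v\,\lambda_T\chi_T .
\end{equation}

\smallskip\noindent\emph{Step 2: times between $T/\beta$ and $T$.}
Let $h(t)$ be the integral from $T/\beta$ to $t$ of the last two terms in \eqref{ode1}. Since $\sigma\le2\lambda\chi$, these terms are $O(\beta\chi_Tt^{-2})$. Thus $h(T)=O(\beta^{-1})\lambda_T\chi_T$.

The function $\sigma-h$ is nonincreasing. If it is positive at $T$, then \eqref{ode1} gives
\[
\frac1{\sigma(T)-h(T)}\ge\frac1{\sigma(T/\beta)}+\int_{T/\beta}^T\frac{t^\alpha\dd t}{\beta^3A}
=\frac1{\sigma(T/\beta)}+\frac{1-O(\beta^{-1})}{\lambda_T\chi_T}.
\]
In either case, \eqref{step1} yields $\psi/\chi_T\le v/(1+v)+O(\beta^{-1}\log\beta)$ at time $T$. Equivalently,
\begin{equation}\label{step2}
\sum_zc(z)\cos\xi z\ge\frac{\chi_T}{\lambda_T}\Big(\frac1{1+v}-O\Big(\frac{\log\beta}\beta\Big)\Big).
\end{equation}

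\smallskip\noindent\emph{Step 3: the decay of $\chi$.}
Define the test function
\[
\varphi(z)=\frac1{N\lambda_T}\sum_{|\xi|\le\lambda_T}\frac{\cos\xi z}{1+v(\xi)} .
\]
As $N\to\infty$, the sum $(N\lambda_T)^{-1}\sum_{|\xi|\le\lambda_T}$ becomes the integral $\alpha_0\int_0^{\pi\beta/2}{\rm d}v$, uniformly in $T\le r$. For large $N$, Parseval's identity and \eqref{step2} therefore give
\[
\max|\varphi|=O\Big(\frac{\log\beta}\beta\Big),\qquad\lambda_T\sum_z\varphi(z)^2\le\alpha_0,\qquad
\lambda_T\sum_z\varphi(z)c(z)\ge\alpha_0\chi_T\Big(1-O\Big(\frac{\log^2\beta}\beta\Big)\Big).
\]
Now use $c^2/(\chi+c)\ge2\varphi c-\varphi^2(\chi+c)$ and $\lambda_T\sum_zc(z)=\chi_T$. By \eqref{ode2},
\[
T\chi'(T)\le-\alpha_0\chi_T\big(1-O(\beta^{-1}\log^2\beta)\big).
\]
The implicit constant does not depend on $C_0$, since we only used $0<\alpha\le\alpha_0$. For large $C_0$ this contradicts \eqref{touch}.\qed

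\section{Local uniqueness of large clusters}\label{sec-uniq}
In Sections \ref{sec-uniq}--\ref{sec-Rlow} we fix a sequence $(p_k)$ satisfying \eqref{kernel} and $\theta>0$. At scale $r$, an open edge is \emph{short} if it lies in $\omega_r$, and \emph{long} otherwise. Let $K_r(x)$ be the cluster of $x$ in $\omega_r$. Call $x$ \emph{tiny} if $K_r(x)\subset[x-\sqrt r,x+\sqrt r]$. For an interval $I$, let $\cG(I)$ be the largest cluster of $\omega_r|_I$, with ties broken by a fixed rule.

\begin{definition}
(1) A sequence of scales $r\to\infty$ is \emph{regular} if, for each $M\in\N$, the number of sites of $I=[0,Mr)$ which are neither tiny nor in $\cG(I)$ is $o(r)$ in probability.

(2) Let $I=[a,b)$ with $b-a\ge3r$. A cluster of $\omega_r|_I$ \emph{spans} $I$ if it meets both $[a,a+r)$ and $[b-r,b)$. The number of such clusters is denoted by $\cN_r(I)$.
\end{definition}

Every path of short edges from $(-\infty,a+r)$ to $[b-r,\infty)$ has a subpath which lies in a spanning cluster of $I$. In particular, $\cN_r(I)\le\cN_r(I')$ when $I'\subset I$. The main result of this section is the following.

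\begin{proposition}\label{prop-uniq}
We have $a(r):=\PP[\cN_r([0,8r))\ge2]\to0$ as $r\to\infty$, and the sequence of all scales is regular.
\end{proposition}

We will often use the following observation. The long edges are independent of $\omega_r$, and a given site meets $O(1/r)$ of them on average. By a union bound, their endpoints in an interval of length $O(r)$ have this property:
\begin{itemize}
\item[(L)] w.h.p., they avoid any given $\omega_r$-measurable set whose size is $o(r)$ in probability, and endpoints of distinct long edges are more than $2\sqrt r$ apart.
\end{itemize}
Also, by the ergodic theorem, $|\cC_\infty\cap I|/|I|\to\theta$ in probability as $|I|\to\infty$.

\subsection{Most scales are regular}

\begin{lemma}\label{lem-01}
Fix $M\ge3$. The events $\{0\text{ is not tiny}\}$ and $\{|K_r(0)|>Mr\}$ each differ from $\{0\in\cC_\infty\}$ by an event of probability $o(1)$. Moreover, $\cN_r([0,Mr))\ge1$ w.h.p.
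\end{lemma}

\begin{proof}
Let $K$ be the cluster of $0$ in $\omega$. Given $\omega_r$ with $|K_r(0)|\le Mr$, the probability that no long edge touches $K_r(0)$ is at least $\prod_{k>r}(1-p_k)^{2Mr}\ge c_M>0$ for large $r$. Hence, for every $h$,
\[
\PP[|K|=\infty,\ |K_r(0)|\le Mr]\le\PP[|K|=\infty,\ |K_r(0)|<h]+c_M^{-1}\PP[h\le|K|<\infty].
\]
The right side vanishes as $r\to\infty$ and then $h\to\infty$. On $\{|K|<\infty\}$, both events of the lemma fail for large $r$. This proves the first claim.

If neither $[Mr,2Mr)$ nor $[-2Mr,-Mr)$ is spanned, then $|K_r(x)|\le4Mr$ for all $|x|<Mr$. By the first claim and the ergodic theorem, this has probability $o(1)$. Its probability is at least $\PP[\cN_r([0,Mr))=0]^2$.
\end{proof}

Cluster counts were used to prove uniqueness in \cite{AKN87}. The next proof uses the boundary term of such a count.

\begin{lemma}\label{lem-density}
There is a set $\mathcal J\subset\N$ of density one such that $(2^j)_{j\in\mathcal J}$ is regular.
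\end{lemma}

\begin{proof}
The cycle rank of a finite graph is its number of edges, minus its number of vertices, plus its number of components. A new edge raises it by one if its endpoints were already connected, and otherwise leaves it unchanged. Let $Z(N,r)$ be the mean cycle rank of $\omega_r|_{[0,N)}$.

The increment $Z(N+1,r)-Z(N,r)$ is the mean number of short edges from $0$ to $[1,N]$, minus the mean number of clusters of $\omega_r|_{[1,N]}$ which they hit. It is nondecreasing in $N$, with a finite limit $z(r)$. Therefore
\[
\Phi(N,r):=Nz(r)-Z(N,r)
\]
is nonnegative and nondecreasing in $N$.

Let $\tau(k)$ be the probability that $0$ and $k$ are connected. By mixing, $\PP[0,k\in\cC_\infty]\to\theta^2$. The probability that $0$ and $k$ lie in the same finite cluster tends to $0$. So $\tau(k)\le\theta^2+o(1)$. Cut $[0,mN)$ into $m$ intervals of length $N$, put back the edges between them one at a time, and let $m\to\infty$. This gives
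\begin{equation}\label{Phi-up}
\Phi(N,r)\le\sum_{k\le r}kp_k\tau(k)\le\theta^2\sum_{k\le r}kp_k+o(\log r).
\end{equation}

Next we bound the growth of $\Phi$ from below. At most $N/(Mr)$ clusters of $\omega_r|_{[0,N)}$ have more than $Mr$ sites. Add the open edges with length in $(r,2r]$ and both ends in such clusters. All but $N/(Mr)$ of them raise the cycle rank. Letting $N\to\infty$ and using Harris' inequality, we get
\[
z(2r)-z(r)\ge\PP[|K_r(0)|>Mr]^2\sum_{r<k\le2r}p_k-\frac1{Mr}.
\]
By Lemma \ref{lem-01}, and since $M$ is arbitrary,
\begin{equation}\label{z-low}
2r\,(z(2r)-z(r))\ge2r\,\theta^2\sum_{r<k\le2r}p_k-o(1).
\end{equation}
In the other direction, an edge raises the cycle rank of $[0,2r)$ only if its ends are connected in $[0,2r)$ without it. Hence
\begin{equation}\label{Z-up}
Z(2r,2r)-Z(2r,r)\le\theta^2\sum_{r<k\le2r}(2r-k)p_k-D(2r)+o(1),
\end{equation}
where
\[
D(N)=\sum_{\substack{x,y\in[0,N)\\ y-x>N/2}}p_{y-x}\,\PP[x,y\in\cC_\infty\text{ and they are not connected in }[0,N)].
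\]
Subtracting \eqref{Z-up} from \eqref{z-low} and using $\Phi(r,r)\le\Phi(2r,r)$, we find
\[
\Phi(2r,2r)-\Phi(r,r)\ge\theta^2\sum_{r<k\le2r}kp_k+D(2r)-o(1).
\]
Sum this over dyadic $r$ and compare with \eqref{Phi-up}. The main terms cancel, leaving $\sum_{j\le J}D(2^j)=o(J)$. Thus $D(2^j)\to0$ along a set $\mathcal J$ of density one.

Let $N=2^j$ with $j\in\mathcal J$. In probability, all but $o(N^2)$ pairs of $\cC_\infty\cap[0,N)$ at distance more than $N/2$ are connected in $[0,N)$. Fix a small $\varepsilon>0$. The sets $\cC_\infty\cap[0,\varepsilon N)$ and $\cC_\infty\cap[(1-\varepsilon)N,N)$ have size of order $N$, so a single cluster of $[0,N)$ contains all but $o(N)$ sites of both. Every site at distance more than $\varepsilon N$ from $N/2$ is more than $N/2$ away from one of these two sets. As $\varepsilon$ is arbitrary, one cluster contains all but $o(N)$ sites of $\cC_\infty\cap[0,N)$.

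Finally, cover $[0,MN)$ by intervals of length $N$ which overlap by half. Their large clusters meet w.h.p.\ and use only edges of $\omega_N$. Together with Lemma \ref{lem-01}, this proves regularity.
\end{proof}

\subsection{Proof of Proposition \ref{prop-uniq}}
Regularity still allows a second spanning cluster with $o(r)$ sites. The next lemma excludes it at some scales.

\begin{lemma}\label{lem-ampl}
We have $\liminf_{r\to\infty}a(r)=0$.
\end{lemma}

\begin{proof}
Let $W$ be an interval of length $8r$. Put $\zeta_r(W)=1$ if $\cN_r(W)=0$, and $\zeta_r(W)=0$ if $\cN_r(W)\ge2$. If $\cN_r(W)=1$, let $\zeta_r(W)$ be the fraction of $W$ occupied by the spanning cluster. Let $b(r)=\EE\zeta_r(W)$. For large $r$ we have $b(r)>0$, since $\omega_r|_W$ is connected with positive probability.

Fix a large power of two $L$, and put $s=Lr$ and $I=[0,8s)$. Short and long refer to scale $r$. If $I$ contains no long edge, then $\zeta_s(I)\ge\zeta_r([0,8r))/L$. So for all large $r$,
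\begin{equation}\label{b-crude}
b(Lr)\ge c_L\,b(r),\qquad c_L>0 .
\end{equation}

We improve this when $r\to\infty$ along the regular sequence of Lemma \ref{lem-density}. The constants $c,C$ below do not depend on $L$. For $0\le i<n:=\lfloor L/10\rfloor$, set
\[
W_i=2s+10ir+[0,8r),\qquad U_i=2s+10ir+[9r,10r),
\]
and let $V_i$ be the part of $I$ to the right of $W_i$. Let $F_i$ be the event that one of the following holds:
\begin{itemize}
\item $\cN_r(W_i)=0$ and no long edge touches $W_i$;
\item $\cN_r(W_i)=1$, exactly one long edge touches $W_i$, and it joins the spanning cluster to a cluster of $\omega|_{U_i}$ with at least $\theta r/2$ sites.
\end{itemize}
The mean number of long edges touching $W_i$ is bounded, and $U_i$ has such a cluster w.h.p. Hence
\[
\PP[F_i\mid\omega_r]\le C\zeta_r(W_i),\qquad cb(r)\le f:=\PP[F_i]\le Cb(r).
\]
The only edges relevant to both $F_i$ and $F_j$ are those between $W_i$ and $W_j$, and both events require them to be closed. So $\PP[F_i\cap F_j]\le(1+C|i-j|^{-2})f^2$ for $i\ne j$. The second moment method gives
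\[
\PP\Big[\bigcup_iF_i\Big]\ge\frac{nf}{1+(n+C)f}.
\]

Let $T_i$ be the event that both of the following hold:
\begin{itemize}
\item $\cG(V_i)$ has at least $\theta s$ sites and contains each cluster of $\omega|_{U_i}$ with at least $\theta r/2$ sites;
\item if $x\in V_i\setminus\cG(V_i)$ is an endpoint of a long edge not touching $W_i$, then $x$ is tiny and lies at distance more than $\sqrt r$ from $W_i$ and from the endpoints of all other such edges.
\end{itemize}
By regularity and (L), $T_i$ holds w.h.p. It depends neither on the edges inside $W_i$ nor on the long edges touching $W_i$. Therefore $\PP[F_i\setminus T_i]\le Cb(r)\PP[T_i^c]=o(b(r))$.

On $F_i\cap T_i$, every spanning cluster of $\omega_s|_I$ contains $\cG(V_i)$. To see this, take a simple path from $[0,s)$ to $[7s,8s)$ in a cluster which does not. It uses no long edge touching $W_i$ and does not meet a spanning cluster of $W_i$. So it jumps over $W_i$ by a long edge, landing at some $x\in V_i\setminus\cG(V_i)$ with $x<4s$. By $T_i$ it can never leave $K_r(x)$ afterwards, a contradiction. Consequently
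\begin{equation}\label{b-fine}
\PP[\zeta_s(I)\ge\theta/8]\ge\frac{nf}{1+(n+C)f}-o(b(r)).
\end{equation}

If $b(r)\le L^{-1/2}$, then \eqref{b-fine} gives $b(Lr)\ge c\sqrt L\,b(r)\ge2b(r)$ for large $r$ in the regular sequence. The scales $r=L^m$ lie in that sequence for a set of $m$ of density one. If $b(r)\le L^{-1/2}$ held for all large $r$ of this kind, then together with \eqref{b-crude} we would get $b(L^m)\to\infty$, which is absurd. So $b(r)>L^{-1/2}$ for infinitely many of them. For those, \eqref{b-fine} gives $a(Lr)\le CL^{-1/2}+o(1)$. Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-uniq}]
Let $I$ be an interval with $10r\le|I|\le Mr$, where $M$ is fixed. Outside an event of probability $Ma(r)+o(1)$, the graph $\omega_r|_I$ has a spanning cluster $K$, and $\cN_r(W)\le1$ for each $W=[ir,(i+8)r)\subset I$. In that case,
\begin{equation}\label{catch}
\text{every path of $\omega_r|_I$ whose ends are at least $9r$ apart lies in $K$,}
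\end{equation}
because the path and $K$ both span one of the intervals $W$. In particular, $K$ contains each $x\in I$ with $|K_r(x)|>20r$ at distance at least $10r$ from the ends of $I$.

Now let $100r\le s\le10^4r$ and $I=[0,4s)$. By Lemma \ref{lem-01} and (L), we may also assume that endpoints in $I$ of distinct long edges are more than $2\sqrt r$ apart, and that each such endpoint $x$ is tiny or has $|K_r(x)|>20r$.

A spanning cluster of $\omega_s|_I$ contains a simple path from $[0,s)$ to $[3s,4s)$ with interior in $[s,3s)$. If this path has at most one long edge, then it has a stretch of short edges whose ends are $s/2$ apart, so it meets $K$. Otherwise, let $x$ be the start of a stretch between two consecutive long edges. Then $x$ is not tiny, so $x\in K$. In both cases the cluster contains $K$, whence $\cN_s(I)\le1$.

The two halves of $[0,8s)$ are independent, so uniformly for $100r\le s\le10^4r$,
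\[
a(s)\le(Ca(r)+o(1))^2 .
\]
By Lemma \ref{lem-ampl}, we can start at a large $r$ with $a(r)$ as small as we like. Induction then shows that $a(s)\to0$.

To prove regularity, apply \eqref{catch} to $I=[0,Mr)$ at scale $\lfloor\varepsilon r\rfloor$. By Lemma \ref{lem-01}, w.h.p.\ one cluster of $\omega_r|_I$ contains all but $O(\varepsilon r)$ of the sites which are not tiny. For small $\varepsilon$ this cluster is $\cG(I)$. Let $\varepsilon\to0$.
\end{proof}

\subsection{The renormalized graph}
Call $B_j=[jr,(j+1)r)$ a \emph{block}, and write $\cG_j=\cG(B_j)$. Let $J$ be a union of consecutive blocks. The graph $H(J)$ has one vertex $j$ for each $B_j\subset J$. Two vertices $j,j'$ are adjacent if $|j-j'|=1$ or an open edge joins $\cG_j$ to $\cG_{j'}$.

\begin{definition}
The interval $J$ is \emph{perfect} if the following hold.
\begin{itemize}
\item[(P1)] $\cN_r(W)\le1$ for each union $W$ of eight consecutive blocks of $J$.
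\item[(P2)] For consecutive blocks of $J$, $\cG_j$ and $\cG_{j+1}$ are connected in $\omega_r|_{B_j\cup B_{j+1}}$.
\item[(P3)] If $x\in B_j\setminus\cG_j$ is an endpoint of a long edge of $\omega|_J$, then its cluster in $\omega_r|_J$ lies within distance $\sqrt r$ of $x$ and meets no other long edge of $\omega|_J$.
\end{itemize}
\end{definition}

Both $H(J)$ and the property of being perfect depend only on $\omega|_J$.

\begin{lemma}\label{lem-H}
Fix $\ell$ and let $J=[0,\ell r)$. As $r\to\infty$, the interval $J$ is perfect w.h.p., and $H(J)$ converges in law to the $\beta\theta^2$-LRP model on $[0,\ell)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop-uniq} and Lemma \ref{lem-01}, the set $\cG(I)$ differs from $\cC_\infty\cap I$ by $o(r)$ sites in probability, for $I=B_j$ and for $I=B_j\cup B_{j+1}$. This gives (P2). Property (P1) follows from $a(r)\to0$, and (P3) follows from regularity and (L).

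Given $\omega_r$, the edges $\{j,j'\}$ of $H(J)$ with $|j-j'|\ge2$ are independent. By \eqref{kernel} and the ergodic theorem,
\[
\sum_{x\in\cG_j}\sum_{y\in\cG_{j'}}p_{|x-y|}\to\beta\theta^2J_{|j-j'|}\quad\text{in probability},
\]
and the summands tend to $0$ uniformly. This identifies the limit law.
\end{proof}

\section{Upper bounds for resistances on the infinite cluster}\label{sec-Rup}
Call a cluster of $\omega|_I$ \emph{exposed} if an open edge joins it to $\Z\setminus I$. Define
\[
\Sigma(I)=\sum_{K\text{ exposed cluster of }\omega|_I}(1+\diam K)\ \le|I| .
\]

\begin{proposition}\label{prop-Rup}
For every $\varepsilon>0$ there are an even integer $L$ and $C<\infty$ such that $\EE\,\Sigma([0,L^j))\le CL^{j(\delta_*+\varepsilon)}$ for all $j$.
\end{proposition}

Suppose that $J$ is divided into intervals $I_i$, and let $K$ be an exposed cluster of $\omega|_J$. Then $K$ is a union of clusters $K'$ of the graphs $\omega|_{I_i}$, and all of these are exposed. If $x,y\in K$ are connected inside a union $U$ of some of the $I_i$, then they are joined by a chain of distinct clusters $K'$ linked by single edges. Hence
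\begin{equation}\label{chain}
1+R_U(x,y)\le\sum_{K'\subset K\cap U}(1+\diam K'),\qquad\text{and so}\qquad\Sigma(J)\le\sum_i\Sigma(I_i).
\end{equation}

Perfect intervals satisfy a much better bound. Let $\nu(J)$ be the number of long edges with exactly one endpoint in $J$. Let $\Delta(J)$ be two plus the largest number of long edges of $\omega|_J$ which touch a single block.

\begin{lemma}\label{lem-perfect}
There is an absolute constant $C$ such that, if $J$ is perfect,
\[
\Sigma(J)\le C\big[\nu(J)+\Delta(J)(1+\diam H(J))\big]\,\Sigma_{\max},\qquad\Sigma_{\max}:=\max_{B_j\subset J}\Sigma(B_j).
\]
\end{lemma}

\begin{proof}
By (P2), all the $\cG_j$ lie in one cluster $K_0$ of $\omega|_J$. A path of short edges in $J$ whose ends are at least $9r$ apart spans eight consecutive blocks. By (P1) and (P2), it is connected inside these blocks to some $\cG_j$.

Consider a cluster other than $K_0$. Either it has no long edge and lies in an interval of length $9r$, or, by (P3), it has exactly one long edge and lies within distance $\sqrt r$ of its endpoints. At most $\nu(J)$ such clusters are exposed through a long edge. Those exposed through a short edge meet the first or last block, so together they meet $O(\Delta(J))$ blocks. By \eqref{chain}, all these clusters contribute at most $C(\nu(J)+\Delta(J))\Sigma_{\max}$.

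Now suppose that $K_0$ is exposed, and choose $o_j\in\cG_j$. By the first paragraph and (P3), each site of $K_0$ is connected to some $o_j$ inside a union of at most $21$ blocks. So it is within resistance $21\Sigma_{\max}$ of $o_j$.

For each edge $\{j,j'\}$ of $H(J)$, \eqref{chain} gives a unit flow from $o_j$ to $o_{j'}$ inside $B_j\cup B_{j'}$ with energy at most $2\Sigma_{\max}$. An open edge is used by at most $\Delta(J)$ of these flows. Superpose them with weights given by a unit current in $H(J)$. The Cauchy--Schwarz inequality and Thomson's principle give $R_J(o_a,o_b)\le2\Delta(J)\Sigma_{\max}\diam H(J)$ for all $a,b$.
\end{proof}

\begin{lemma}\label{lem-tilt}
For $m\in\N$ there is $C_m$, independent of $r$, with $\EE[\Sigma(B_0)^m\nu(B_0)^m]\le C_m\EE[\Sigma(B_0)^m]$.
\end{lemma}

\begin{proof}
We have $\nu^m\le C_m2^\nu$ and $\EE2^{\nu(B_0)}\le C$. Weighting the measure by $2^{\nu(B_0)}$ replaces the probability $p$ of each long edge leaving $B_0$ by $2p/(1+p)\le1-(1-p)^2$. So these edges are dominated by the union of two independent unweighted copies. With all other edges fixed, $\Sigma(B_0)$ is an increasing and subadditive function of this set of edges. Hence the weighting multiplies its $m$-th moment by at most $2^m$.
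\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Rup}]
Fix $m>2/\varepsilon$ and $L\ge2$. For $0\le i<L$, let $J_i^-$ and $J_i^+$ be the parts of $[0,Lr)$ to the left and right of $B_i$.

Suppose that $\Sigma(B_i)$ is maximal among the $L$ blocks. Split $[0,Lr)$ into $J_i^-$, $B_i$ and $J_i^+$ by \eqref{chain}. Apply Lemma \ref{lem-perfect} to $J_i^\pm$ if it is perfect, and \eqref{chain} if it is not. This gives
\[
\Sigma([0,Lr))\le C\,\Sigma(B_i)\,(\nu(B_i)+Y_i),
\]
where
\[
Y_i=1+\sum_{J\in\{J_i^-,J_i^+\},\,J\ne\emptyset}\Big(\nu_i(J)+\Delta(J)(1+\diam H(J))+L\mathbf 1_{\{J\text{ is not perfect}\}}\Big)
\]
and $\nu_i(J)$ counts the edges of $\nu(J)$ which do not touch $B_i$. Note that $Y_i$ is independent of all edges touching $B_i$, and hence of $\Sigma(B_i)$.

The variable $\nu_i(J)$ is a sum of independent indicators with mean $O(\log L)$. The variable $\Delta(J)$ is a maximum of at most $L$ variables with bounded exponential moments. So both have $L^{2m}$ norm at most $C_m\log L$. Since $\diam H(J)\le L$, Lemmas \ref{lem-H} and \ref{inputs}(3) show that $\|Y_i\|_m\le C_mL^{\delta_*}\log L$ for $r\ge r_0(L,m)$.

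Summing over the maximizing index $i$ and using Lemma \ref{lem-tilt}, we obtain
\[
\|\Sigma([0,Lr))\|_m\le C_mL^{\delta_*+1/m}\log L\ \|\Sigma([0,r))\|_m\qquad(r\ge r_0).
\]
Choose $L$ so that the prefactor is at most $L^{\delta_*+\varepsilon}$, and iterate.
\end{proof}

\section{Lower bounds for resistances on the infinite cluster}\label{sec-Rlow}
Define the almost surely finite capacities
\[
U(n)=\Ca(0,\{x:|x|\ge n\})\ \text{ in }\omega,\qquad V(n)=\Ca((-\infty,0),[n,\infty))\ \text{ in }\omega_n .
\]

\begin{proposition}\label{prop-Rlow}
For each $\gamma\in(0,\delta_*)$ there is $C<\infty$ such that $\PP[V(n)\le Cn^{-\gamma}]\ge9/10$ for all $n$.
\end{proposition}

A \emph{barrier} for a family of paths is a function $\rho\ge0$ on edges whose sum along each path of the family is at least $1$. Its energy is $\sum_e\rho(e)^2$. Recall that $\Ca(A,B)$ is the least energy of a barrier for the simple paths from $A$ to $B$.

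Write $\gamma=\delta_*-6\varepsilon$. Let $q$ be given by Lemma \ref{inputs}(2) for the parameter $\beta\theta^2$. Put $\varkappa=\varepsilon\min\{1,q\}/2$ and $\eta=L^{-\varkappa}$, where $L$ is a large integer. We will prove by induction on $n$ that
\begin{equation}\label{IH}
\PP[U(n)>An^{-\gamma}]\le\eta,\qquad\PP[V(n)>A'n^{-\gamma}]\le\eta^{1/2},\qquad\text{where }A'=\eta^{-3}A .
\end{equation}

At scale $r$, put $h=\lceil\eta r\rceil$. Say that a block is \emph{sealed} if the paths of short edges from its left to its right have a barrier of energy at most $A'r^{-\gamma}$. Say that a site $x$ is \emph{sealed} if the paths of short edges from $x$ to distance at least $h$ have a barrier of energy at most $\eta^2A'r^{-\gamma}$.

These events depend only on the short edges touching the block, respectively the interval $(x-h,x+h)$, and we take the barriers to be supported on those edges. If \eqref{IH} holds at scales $r$ and $h$, then a block is unsealed with probability at most $\eta^{1/2}$, and a site with probability at most $\eta$.

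In the next two lemmas, $L$ is sufficiently large, $n\ge n_0(L)$, and \eqref{IH} is assumed at all scales below $n$. Neither $L$ nor $n_0$ depends on $A$.

\subsection{Crossing an interval}
\begin{lemma}\label{lem-V}
We have $\PP[V(n)>A'n^{-\gamma}]\le\eta^{1/2}$.
\end{lemma}

\begin{proof}
Since $\gamma<1$, we can fix a multiple $M$ of $8$ with $(4/M)(2M)^\gamma\le1/2$. Let $r=\lfloor n/M\rfloor$. The blocks $B_0,B_2,\dots,B_{M-2}$ are sealed independently, and their barriers have disjoint supports. Outside an event of probability $C_M\eta$, the following hold:
\begin{itemize}
\item at least $M/4$ of these blocks are sealed;
\item the long edges have at most $1/\eta$ endpoints in $[0,n)$, and all of them are sealed;
\item these endpoints are at distance at least $h$ from each other and from $\Z\setminus[0,n)$.
\end{itemize}
Average the barriers of $M/4$ sealed blocks, and let $\rho$ be the maximum of this average and the barriers of the endpoints.

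Take a simple path of $\omega_n$ from $(-\infty,0)$ to $[n,\infty)$ with interior in $[0,n)$. If it has no long edge, it crosses all the blocks. Otherwise one of its long edges has an endpoint $x\in[0,n)$, and the adjoining stretch of short edges reaches distance $h$ from $x$. Thus $\rho$ is a barrier. Its energy is at most $(4/M+\eta)A'r^{-\gamma}\le A'n^{-\gamma}$ when $\eta$ is small. Finally, $C_M\eta\le\eta^{1/2}$ for large $L$.
\end{proof}

\subsection{Escaping from a point}
\begin{lemma}\label{lem-U}
We have $\PP[U(n)>An^{-\gamma}]\le\eta$.
\end{lemma}

\begin{proof}
Let $r=\lfloor n/L\rfloor$, $J=[-Lr,Lr)$, $H=H(J)$, $\ell=\lfloor L^{1-\varepsilon}\rfloor$ and $k=\lceil300/\varkappa\rceil$. Call a block \emph{bad} if at least one of the following holds, and \emph{good} otherwise:
\begin{itemize}
\item[(a)] the block, or an endpoint in it of a long edge, is unsealed;
\item[(b)] it contains an endpoint of a long edge at distance less than $h$ from an endpoint of another long edge.
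\end{itemize}

\smallskip\noindent\emph{Step 1: a likely event.} We claim that with probability at least $1-\eta$:
\begin{itemize}
\item[(i)] $J$ is perfect, and the origin and the endpoints in $J$ of long edges are more than $2\sqrt r$ apart from one another;
\item[(ii)] no open edge joins a block $B_j$ with $|j|\le\ell$ to one with $|j|>L/2$;
\item[(iii)] there is a function $f$ on $H$ with $f(0)=1$, $f(j)=0$ for $|j|>\ell$, and energy $\cE_H(f)\le L^\varepsilon\ell^{-\delta_*}$;
\item[(iv)] each block of $J$ is touched by at most $\log L$ long edges;
\item[(v)] each $H$-connected set of $k$ blocks $B_j$ with $|j|\le L/2$ contains fewer than $k/4$ bad blocks.
\end{itemize}
The failure probabilities of (i), (ii) and (iv) are $o(1)$, $O(L^{-\varepsilon})$ and $O(L^{-1})$. That of (iii) is at most $L^{-q\varepsilon}+o(1)$, by Lemmas \ref{lem-H} and \ref{inputs}(2).

For (v), we may replace the long edges touching $J$ by a Poisson process with the same means, at a total variation cost $o(1)$. Condition on the pair of blocks joined by each of these edges, and assume (iv). The edges are then independent, and each endpoint equals a given site with probability $O(1/r)$. The conditioning determines a graph containing $H$ with degrees at most $2+\log L$. This graph has at most $2L(2+\log L)^{2k}$ connected sets of size $k$. Fix one of them within $|j|\le L/2$.

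Given the long edges, (a) has probability at most $\eta^{1/2}+\eta\log L\le2\eta^{1/2}$ for each block, independently for blocks whose indices differ by at least $5$. So $k/8$ blocks of the set satisfy (a) with probability at most $2^k(2\eta^{1/2})^{k/40}$.

For (b), reveal the edges one at a time. Call an edge crowded if it has an endpoint in $J$ within distance $h$ of an endpoint in $J$ of an earlier edge. This has conditional probability $O(\eta\log L)$. If $k/8$ blocks of the set satisfy (b), then at least $k/48$ of the at most $3k\log L$ edges touching these blocks or their neighbours in $\Z$ are crowded. This has probability at most $(Ck\eta\log^2L)^{k/48}$.

For large $L$, both bounds are at most $\eta^{k/100}\le L^{-3}$. So (v) fails with probability $O(L^{-1})+o(1)$. The claim follows from the choice of $\varkappa$.

\smallskip\noindent\emph{Step 2: the barrier.} Assume (i)--(v). For a good block $B_j\subset J$, let $\rho_j$ be the maximum of its own barrier and those of the long-edge endpoints in it. Let $w_j$ be the sum of $|f(i)-f(i')|$ over the edges $\{i,i'\}$ in the $H$-ball of radius $2k$ about $j$. Set $\rho=\sum_{j\text{ good}}w_j\rho_j$.

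By (iv), $\sum_jw_j^2\le(\log L)^{Ck}\cE_H(f)$, and $\rho_j$ has energy at most $(1+\log L)A'r^{-\gamma}$. Each edge lies in the support of at most five of the $\rho_j$. Since $\eta^{-3}\le L^{3\varepsilon}$, for large $L$ we get
\[
\sum_e\rho(e)^2\le(\log L)^{Ck}L^{-\delta_*+5\varepsilon}Ar^{-\gamma}\le An^{-\gamma}.
\]

\smallskip\noindent\emph{Step 3: lengths of paths.} Take a simple path from $0$ to $\{|x|\ge n\}$, and stop it when it first enters a block with $|j|>\ell$. By (ii), the stopped path stays in blocks with $|j|\le L/2$. Both endpoints of each of its long edges lie in $\bigcup_j\cG_j$. Indeed, by (i) and (P3), any other endpoint lies in a dead end which contains neither end of the original path. So the indices of the blocks visited form a walk in $H$.

Cut the stopped path into consecutive segments, ending each one as soon as it has visited $k$ distinct blocks. The last segment may be incomplete. At least one segment is complete, since otherwise $\cE_H(f)\ge1/k$, contrary to (iii).

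Split a complete segment at its long edges into runs of short edges, where a run may be a single site. The blocks visited by a run form an interval, and the run crosses each inner block of that interval. So each visited block is equal or adjacent in $\Z$ to a block which is crossed by a run or contains the start of a run. There are therefore at least $k/3$ blocks of these two kinds.

Discard the starting blocks of the first and last runs. At least $k/3-2\ge k/4$ blocks remain, so one of them, $B_j$, is good by (v). Either a run crosses $B_j$, or a run starts at a long-edge endpoint in $B_j$ and ends at an endpoint of another long edge, at distance at least $h$. In both cases the segment has $\rho_j$-length at least $1$, and hence $\rho$-length at least $w_j$.

Finally, $w_j$ bounds the oscillation of $f$ over this segment together with the next one. Since $f$ falls from $1$ to $0$ along the walk, the path has $\rho$-length at least $1$.
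\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Rlow}]
Fix $L$ and $n_0$ as in Lemmas \ref{lem-V} and \ref{lem-U}, with $\eta^{1/2}\le1/10$. Choose $A$ so large that \eqref{IH} holds for $n<n_0$. The two lemmas extend it to all $n$.
\end{proof}

\section{Strict monotonicity}\label{sec-strict}
We return to the $\beta$-LRP model. As for the distance exponent in \cite{Ba22}, we show that every scale contributes to the derivative in Russo's formula.

\begin{proposition}\label{prop-strict}
If $\beta_1<\beta_2$, then $\delta(\beta_1)>\delta(\beta_2)$.
\end{proposition}

\begin{proof}
Let $n=2^m$ and $\mathsf R=R_{[0,n)}(0,n-1)$. It suffices to show that for each $\beta$,
\begin{equation}\label{deriv}
\liminf_{m\to\infty}\,-m^{-1}\partial_\beta\log\EE\mathsf R>0 .
\end{equation}
The proposition then follows by integrating over $(\beta_1,\beta_2)$, using Fatou's lemma and Lemma \ref{inputs}(1).

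Let $h$ be the voltage of the unit current from $0$ to $n-1$ in $[0,n)$. Its energy is $\mathsf R=h(0)-h(n-1)$. Opening a closed edge $\{x,y\}$ lowers $\mathsf R$ by
\[
t(x,y)=\frac{(h(x)-h(y))^2}{1+R_{[0,n)}(x,y)} .
\]
So $-\partial_\beta\EE\mathsf R$ is the mean of the sum of $J_{|x-y|}t(x,y)$ over closed edges. The sum of $t(x,y)$ over open edges is at most $\mathsf R$.

For a dyadic interval $I\subset[0,n)$, let $t(I)$ and $r(I)$ be the averages of $t(x,y)$ and $1+R_I(x,y)$ over $x,y\in I$. Let $h_I$ be the average of $h$ on $I$, and put $T_i=\EE\sum_{|I|=2^i}t(I)$. Since $\sum_{I\ni x,y}|I|^{-2}\le2|x-y|^{-2}$,
\begin{equation}\label{Ti}
\sum_{i=1}^mT_i\le C(-\partial_\beta\EE\mathsf R+\EE\mathsf R).
\end{equation}
If $I'$ is one half of $I$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{half}
|h_{I'}-h_I|\le2\sqrt{r(I)t(I)} .
\end{equation}

Fix $j<m$ and contract the dyadic intervals $B$ of length $2^j$, keeping one edge, chosen by a fixed rule, between each joined pair. The result is the $\beta$-LRP model on $2^{m-j}$ sites. Let $g$ be its unit current from the first site to the last. Let $\mu$ be the measure with mass $1$ at each of $0$ and $n-1$, plus mass $|g_e|$ at each end of each retained edge $e$. It is independent of the edges inside the intervals $B$. By Lemma \ref{inputs}(1) and (4), for $i\le j$,
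\begin{equation}\label{mu}
\EE\sum_{|I|=2^i}\mu(I)^2r(I)\le C2^{i\delta}\,\EE\sum_B\mu(B)^2\le C2^{-(j-i)\delta}n^\delta .
\end{equation}

Summation by parts expresses the difference between the first and last averages $h_B$ as the sum of $g_e(h_B-h_{B'})$ over the retained edges. Hence
\[
\mathsf R\le\sum_{e=\{x,y\}}|g_e|\,|h(x)-h(y)|+\sum_B\sum_{x\in B}\mu(x)|h(x)-h_B| .
\]
Expand $h(x)-h_B$ along the dyadic intervals containing $x$. By \eqref{half}, \eqref{mu} and the Cauchy--Schwarz inequality,
\[
cn^\delta\le\EE\mathsf R\le C2^{-j\delta/2}n^\delta+Cn^{\delta/2}\sum_{i\le j}2^{-(j-i)\delta/2}\sqrt{T_i}.
\]
For $j\ge j_0(\beta)$ the first term on the right can be absorbed, and we get $n^\delta\le C\sum_{i\le j}2^{-(j-i)\delta/2}T_i$. Summing over $j$ gives $\sum_iT_i\ge c(m-j_0)n^\delta$. With \eqref{Ti}, this proves \eqref{deriv}.
\end{proof}

\section{The proofs of Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor}}\label{sec-final}
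We begin with Theorem \ref{thm2}, since it implies the continuity of $\delta$. The passage from resistance and volume to the random walk follows the standard route of \cite{BJKS08,KM08}. We include the short argument needed for exponents.

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $R_n=R(0,[-n,n]^c)$, and let $K^n$ be the cluster of $0$ in $\omega|_{[-n,n]}$.

\smallskip\noindent\emph{Resistance and volume.}
By Proposition \ref{prop-Rup} and the Borel--Cantelli lemma, almost surely $\Sigma([-L^j/2,L^j/2))\le L^{j(\delta_*+2\varepsilon)}$ for all large $j$. On $\{0\in\cC_\infty\}$, the cluster of $0$ in any finite interval is exposed. So almost surely on this event,
\begin{equation}\label{Dn}
D_n:=\max_{x\in K^n}R(0,x)\le n^{\delta_*+o(1)},\qquad R_n\le D_n+1 .
\end{equation}

Fix $\gamma\in(0,\delta_*)$. Let $E_r$ be the event that, at scale $r$:
\begin{itemize}
\item no long edge touches $[-9r,9r)$;
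\item every spanning cluster of $[r,9r)$ or $[-9r,-r)$ has at least $\theta r$ sites;
\item the translates of $V(r)$ to the blocks $B_2$ and $B_{-3}$ are at most $Cr^{-\gamma}$.
\end{itemize}
The first condition is independent of the others. By Propositions \ref{prop-uniq} and \ref{prop-Rlow}, $\PP[E_r]\ge c$ for large $r$. If $E_r$ holds, $n\ge9r$ and $0\in\cC_\infty$, then $R_n\ge r^\gamma/(2C)$ and $|K^n|\ge\theta r$.

Let $T=\lceil\log n\rceil^2$ and $r_j=\lceil n^{1-\varepsilon}\rceil T^j$ for $0\le j\le\sqrt{\log n}$. Define $E'_r$ like $E_r$, but forbid only the long edges of length at most $Tr$. The events $E'_{r_j}$ depend on disjoint sets of edges, and $\PP[E_r'\setminus E_r]\le C/T$. So the probability that no $E_{r_j}$ occurs is $O(1/\log n)$. This is summable along $n=\lceil\exp((1+\varepsilon)^i)\rceil$. Since $R_n$ and $|K^n|$ increase with $n$, and $\varepsilon$ and $\gamma$ are arbitrary, almost surely on $\{0\in\cC_\infty\}$,
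\begin{equation}\label{RV}
R_n=n^{\delta_*+o(1)},\qquad|K^n|=n^{1+o(1)}.
\end{equation}
Also $\sum_{|x|\le n}\deg(x)=O(n)$ by the ergodic theorem.

\smallskip\noindent\emph{Exit times.}
Let $g_n(x)$ be the mean number of visits to $x$ before $\tau_n$, divided by $\deg(x)$. Then $0\le g_n\le g_n(0)=\cE(g_n)=R_n$, and $\mathbf E_0\tau_n=\sum_xg_n(x)\deg(x)$. This gives the upper bound.

Let $m=\lfloor n^{1-\varepsilon}\rfloor$. For $x\in K^m$ and large $n$, we have $|g_n(0)-g_n(x)|^2\le D_mR_n\le R_n^2/4$. Hence $\mathbf E_0\tau_n\ge R_n|K^m|/2$, which gives the lower bound.

\smallskip\noindent\emph{Return probabilities.}
Put $P_t=\mathbf P_0[X_t=0]/\deg(0)$ and $G(\mu)=\sum_{t\ge0}(1-\mu)^tP_t$ for $\mu\in(0,1/2)$. Then
\[
G(\mu)^{-1}=\inf\Big\{(1-\mu)\cE(f)+\mu\sum_x\deg(x)f(x)^2:\ f(0)=1\Big\}.
\]
Taking $f=g_n/R_n$ gives $G(\mu)^{-1}\le R_n^{-1}+O(\mu n)$. Conversely, if $f(0)=1$, then either $\cE(f)\ge1/(4D_n)$ or $f\ge1/2$ on $K^n$. Choose $n=\lceil\mu^{-1/(1+\delta_*)}\rceil$. By \eqref{Dn} and \eqref{RV},
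\[
G(\mu)=\mu^{-a+o(1)},\qquad a=\frac{\delta_*}{1+\delta_*}>0 .
\]
By the spectral theorem, $P_{2t}$ is nonincreasing and $P_{2t+1}\le P_{2t}$. Therefore
\[
tP_{2t}\le CG(1/t),\qquad G(\mu)\le CG(1/t)+P_{2t}/\mu .
\]
Taking $\mu=t^{-1-\varepsilon}$ in the second inequality and letting $\varepsilon\to0$, we conclude that $P_{2t}=t^{a-1+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Proposition \ref{prop-up} gives \eqref{explicit}. Since $\cot x\le1/x$, it follows that $\beta\le2+2/(\pi^2\delta)$. Together with Proposition \ref{prop-low}, this proves \eqref{asym}. Strict monotonicity is Proposition \ref{prop-strict}, and $\delta(\beta)\to1$ as $\beta\to0$ by Lemma \ref{inputs}(1).

It remains to prove continuity. Suppose that $\beta_j\to\beta$ and $|\delta(\beta_j)-\delta(\beta)|>2\varepsilon$ for all $j$. We choose $2=k_1<k_2<\cdots$ recursively, and define $p_1=1$ and $p_k=1-e^{-\beta_jJ_k}$ for $k_j\le k<k_{j+1}$.

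Given $k_1,\dots,k_j$, apply Theorem \ref{thm2} to the sequence obtained by setting $k_{j+1}=\infty$. It has $\theta=1$, so there is $n_j>j$ such that
\[
\big|\log R_{n_j}/\log n_j-\delta(\beta_j)\big|<\varepsilon
\]
with probability at least $3/4$. Now choose $k_{j+1}$ so large that, with parameter $\sup_i\beta_i$, an edge of length at least $k_{j+1}$ touches $[-n_j,n_j]$ with probability at most $1/8$.

For the final sequence $(p_k)$, the displayed event has probability at least $1/2$ for every $j$. But this sequence satisfies \eqref{kernel} with limit $\beta$ and has $\theta=1$. This contradicts Theorem \ref{thm2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\beta_c<\infty$ by \cite{NS86}. By \eqref{AN} and the right-continuity of $\theta$, we have $\beta\theta(\beta)^2\ge1$ for all $\beta\ge\beta_c$. So Theorem \ref{thm2} applies, and $d_s=2/(1+\delta(\beta\theta^2))$.

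The right side of \eqref{explicit} is decreasing in $\delta$, and at $\delta=1/2$ it equals $\frac12+\frac3{2\pi}<1$. Hence $\delta(\beta\theta^2)<1/2$, that is, $d_s>4/3$. The function $\beta\theta(\beta)^2$ is strictly increasing on $[\beta_c,\infty)$, and $\theta(\beta)\to1$ as $\beta\to\infty$ \cite{NS86,IN88}. The remaining claims now follow from Theorem \ref{thm1}.
\end{proof}

\end{document}
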